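\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\title{Rainbow Hamilton cycles in almost optimally bounded colourings of complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge-colouring is $b$-bounded if no colour is used on more than $b$ edges. A problem going back to Erd\H{o}s, Stein, Hahn and Thomassen asks for the largest $b$ such that every $b$-bounded colouring of $K_n$ has a rainbow Hamilton cycle. Counting colours shows that $b<n/2$, and Albert, Frieze and Reed proved that one can take $b$ to be about $n/64$. We show that the answer is $(1/2-o(1))n$. This establishes the asymptotic form of the conjectures of Hahn and of Hahn and Thomassen, which was previously known when each colour appears only rarely at each vertex.

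\medskip\noindent\emph{Keywords:} rainbow Hamilton cycles, bounded edge-colourings, absorption.
\end{abstract}

\section{Introduction}
How often must colours be repeated on the edges of $K_n$ if we want to avoid a rainbow Hamilton cycle? Here a subgraph is \emph{rainbow} if its edges have distinct colours. We call an edge-colouring \emph{$b$-bounded} if every colour is used on at most $b$ edges. Such a colouring need not be proper, and a whole colour class may be a star.

The question was raised by Erd\H{o}s and Stein. Erd\H{o}s, Ne\v{s}et\v{r}il and R\"odl~\cite{ENR} showed that for constant $b$ and large $n$, every $b$-bounded colouring of $K_n$ has a rainbow Hamilton cycle. In the other direction, $K_n$ has a $\lceil n/2\rceil$-bounded colouring with only $n-1$ colours, and this has no such cycle. Two conjectures, stated for paths, predicted that a shortage of colours is essentially the only obstruction.

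\begin{conjecture}[Hahn, \cite{Hahn}]\label{con:H}
Every $n/2$-bounded colouring of $K_n$ has a rainbow Hamilton path.
\end{conjecture}
\begin{conjecture}[Hahn and Thomassen, \cite{HT}]\label{con:HT}
Every $(n/2-1)$-bounded colouring of $K_n$ has a rainbow Hamilton path.
\end{conjecture}

Both statements are slightly too strong. Maamoun and Meyniel~\cite{MM} disproved the first, and Pokrovskiy and Sudakov~\cite{PSStein} disproved the second. These counterexamples only affect lower order terms, and they leave open whether $1/2$ is the right constant.

There is a long line of positive results. Hahn and Thomassen~\cite{HT} found rainbow Hamilton cycles for $b$ of order $n^{1/3}$, and Frieze and Reed~\cite{FR} for $b$ of order $n/\log n$. Albert, Frieze and Reed~\cite{AFR} reached $b=cn$ for every $c<1/64$. Coulson and Perarnau~\cite{CP} extended the linear bound, with a smaller constant, to Dirac graphs. The constant $1/2$ has been obtained under additional local assumptions. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} did this for proper colourings. Kim, K\"uhn, Kupavskii and Osthus~\cite{KKKO} did it when each colour appears at most $n/\log^C n$ times at each vertex, for a suitable constant $C$. Both papers in fact find many edge-disjoint cycles. See~\cite{EGJblow} for other spanning subgraphs under local assumptions, and~\cite{BMMP} for the recent solution of Andersen's conjecture on rainbow paths in proper colourings.

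To summarise, as far as we know, for general colourings the problem had been solved only up to a constant factor. We solve it asymptotically.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and all sufficiently large $n$, every $(1-\eps)n/2$-bounded colouring of $K_n$ has a rainbow Hamilton cycle.
\end{theorem}

Thus Conjectures~\ref{con:H} and~\ref{con:HT} hold asymptotically. Under the exact hypothesis of Conjecture~\ref{con:H} we get the following.

\begin{corollary}\label{cor}
Every $n/2$-bounded colouring of $K_n$ has a Hamilton cycle with $n-o(n)$ distinct colours.
\end{corollary}

Our proof shares two broad ideas with the work of Pokrovskiy and Sudakov~\cite{PS} on edge-disjoint rainbow spanning trees. They start with stars and make exchanges between them so that a few hard-to-cover vertices, the roots, are covered from the outset. The remaining vertices are then brought in by switches which use spare colours. We too cover the hard vertices first and finish with switches which use spare colours. The other ideas that we borrow are credited in Section~\ref{sec:sketch}.

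\subsection*{Notation}
All colourings are edge-colourings, and $c(e)$ is the colour of $e$. We write $d_c(v)$ for the number of colour $c$ edges at $v$, and $d_Q(v)=\sum_{c\in Q}d_c(v)$. An edge $e$ containing $v$ is \emph{light at $v$} if $d_{c(e)}(v)\le n^{0.7}$. Let $\ell_c(v)$ be the number of colour $c$ edges which are light at $v$, and let $\ell(v)=\sum_c\ell_c(v)$.

An \emph{arc} is an ordered pair $uv$ of distinct vertices, and it has colour $c(uv)$. Every vertex $v$ has two \emph{ports}, $v^+$ and $v^-$. The arc $uv$ \emph{uses} the ports $u^+$ and $v^-$.

A \emph{weight function} $\omega$ is a non-negative function on a finite set. We write $\omega(U)$ for its sum over $U$, and $\|\omega\|$ for its total. If $x$ is a weight function on arcs, then $x(\pi)$ is the weight of the arcs using the port $\pi$, and $x(c)$ is the weight of the arcs of colour $c$.

Throughout, $n$ is sufficiently large and implicit constants may depend on $\eps$. We use Chernoff's bound and McDiarmid's inequality. The latter says that if $X$ is a function of independent random variables, and changing the $j$th one changes $X$ by at most $c_j$, then $\mathbb P(|X-\E X|\ge t)\le2\exp(-2t^2/\sum_jc_j^2)$.

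\section{Proof sketch}\label{sec:sketch}
If every arc is given weight $1/(n-1)$, then every port has weight $1$ and every colour has weight less than $1$. So there is a fractional solution, and we would like to round it. Large monochromatic stars cause two difficulties. They create large codegrees, so the semi-random method does not apply directly. They also create vertices which see very few colours. Such a vertex cannot be left until the end, since by then all its colours may be gone.

Fortunately, few vertices have few light edges. These vertices, together with a sparse random set, will be our \emph{roots}. The proof has three steps.
\begin{enumerate}[(1)]
\item Choose the roots, and build a small rainbow absorber which can join suitable paths into a Hamilton cycle. Each root gets two private sets of potential neighbours in the absorber.
\item Repair the fractional solution so that it avoids the vertices and colours of the absorber.
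\item Round the fractional solution to get a rainbow family of paths, two edges into the absorber at \emph{every} root, and a set of spare colours. Then attach the ends of the paths to roots by switches.
\end{enumerate}

In step (1) we use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. The absorber is built around a permutation network, an idea which appears in~\cite{KLOP,MP}. Its connections come from Lemma~\ref{lem:connect}, a variant of a lemma of Lo~\cite{Lo} about properly coloured paths.

Step (2) is a flow argument. A vertex which has lost a large star to the absorber is compensated with extra weight on its light edges.

Step (3) is the heart of the proof. We cut the colour classes into stars, view each star as an edge between its centre and its colour, and exchange stars at random along alternating paths. This device is due to Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP}, who used it to find almost full transversals in equi-$n$-squares. An earlier approach to large codegrees is that of Kahn and Kayll~\cite{KK}. We need a version which loses nothing at the roots, and in which the spare colours and the uncovered ports are well spread (Lemma~\ref{lem:round}). Given this, each end of a path can be joined to its own root by an edge of a spare colour, and the root gives up one of its two edges in exchange.

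\section{Exchanging stars}
In this section we prove the rounding lemma. We use the following theorem.

\begin{theorem}[Ehard, Glock and Joos, \cite{EGJ}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $r\ge2$ and $\gamma=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\gamma^2})$ edges. Given at most $\exp(\Delta^{\gamma^2})$ weight functions on $E(\mathcal H)$, there is a matching $M$ such that $g(M)=(1\pm\Delta^{-\gamma})\|g\|/\Delta$ for each of these functions $g$ which satisfies $\|g\|\ge\Delta^{1+\delta}\max g$.
\end{theorem}

Put $\alpha=10^{-5}$. We need a fractional form of Theorem~\ref{thm:EGJ}.

\begin{lemma}\label{lem:nibble}
Let $\mathcal H$ be a hypergraph with at most $n^2$ edges, each of size $2$ or $3$. Let $y$ be a weight function on $E(\mathcal H)$ with weight at most $1$ at every vertex and at most $n^{-0.07}$ at every pair of vertices. Given at most $n^2$ weight functions $g$ on $E(\mathcal H)$ with $\max g\le n^{-0.2}$, there is a matching $M$ such that each of them satisfies
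\[g(M)\ge(1-n^{-2\alpha})\sum_ey_eg(e)-n^{-0.1}.\]
\end{lemma}
\begin{proof}
Let $\Delta=n^3$. Replace each edge $e$ by $\lfloor\Delta y_e\rfloor$ copies, and pad each copy to size $4$ with new vertices of its own. Degrees are now at most $\Delta$ and codegrees at most $\Delta^{0.98}$. We may ignore any $g$ with $\sum_ey_eg(e)<n^{-0.1}$. Any other $g$ gives the copies total weight at least $\Delta(\sum_ey_eg(e)-1/n)\ge\Delta^{1.02}\max g$. Apply Theorem~\ref{thm:EGJ} with $r=4$ and $\delta=0.02$.
\end{proof}

In the next lemma, the requests will correspond to the edges needed at the roots.

\begin{lemma}\label{lem:round}
Let a complete graph on at most $n$ vertices be coloured from a set of at most $3n$ colours. Let $x$ be a weight function on its arcs with $\max x\le n^{-0.99}$ and $x(\pi)\le1$ for every port $\pi$. Let $I$ be a set of \emph{requests}, where each $i\in I$ has a probability distribution $\phi_i$ on the colours. Suppose that
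\[x(c)+\sum_{i\in I}\phi_i(c)\le1-\eps/3\qquad\text{for every colour }c.\]
Let $\Omega_1$ and $\Omega_2$ be families of at most $n^2$ weight functions, on ports and on colours respectively, all with $\|\omega\|\le2$ and $\max\omega\le n^{-1/4}$.

Then there are a set $F$ of arcs, colours $c_i$ with $\phi_i(c_i)>0$ for $i\in I$, and a set $R$ of colours, such that the following hold.
\begin{enumerate}[(i)]
\item No two arcs of $F$ share a port. The colours of the arcs of $F$ and the colours $c_i$ are all distinct, and lie outside $R$.
\item For $\omega\in\Omega_1$, the ports used by $F$ have $\omega$-weight at least $\sum_\pi\omega(\pi)x(\pi)-n^{-\alpha}$.
\item For $\omega\in\Omega_2$, we have $\omega(R)\ge\eps\|\omega\|/4-n^{-\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta=n^{-0.01}$ and $\zeta=n^{-0.009}$. Let $D$ be a power of two with $n^{0.9}\le D<2n^{0.9}$. Replace $x$ by $(1-3\theta)x$, which changes the sum in (ii) by at most $6\theta$.

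\medskip\noindent\emph{An auxiliary multigraph.}
In this proof, a \emph{star} is a set of arcs with a common colour and a common port (its \emph{centre}), whose weight is between $(1-\theta)/D$ and $1/D$. Fix a maximal family of disjoint stars, and call the arcs outside them \emph{loose}. Since $\max x\le\theta/D$, the loose arcs with a given port and a given colour have weight less than $1/D$.

Define a bipartite multigraph $\Gamma$ on the ports, the requests, the colours and some leaves as follows.
\begin{itemize}
\item Each star of the family gives one edge, from its centre to its colour.
\item Each port $\pi$ gets a \emph{bundle} of $\lceil D(x^\circ(\pi)+\theta)\rceil$ pendant edges. Here $x^\circ(\pi)$ is the weight of the arcs which use $\pi$ but are not in a star with centre $\pi$.
\item Each colour $c$ gets a \emph{bundle} of $\lceil D(x^\circ(c)+\theta)\rceil$ pendant edges, where $x^\circ(c)$ is the weight of the loose arcs of colour $c$. It also gets a \emph{spare bundle} of $\lceil\eps D/4\rceil$ pendant edges.
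\item Round the matrix $(D\phi_i(c))$ so that every entry, row sum and column sum goes to its floor or ceiling. This is possible by the integrality of flows. Join $i$ to $c$ by the resulting number of \emph{request edges}.
\end{itemize}
Every request has degree $D$. A port has degree at most $D(\frac{1-3\theta}{1-\theta}+\theta)+1\le D$. A colour has degree at most $D(1-\eps/3+\theta+\eps/4)+3\le D$. By K\"onig's theorem, $E(\Gamma)$ splits into $D$ matchings, and each of them covers every request.

By a \emph{node} we mean a bundle, a spare bundle, or the single edge given by a star. The nodes partition the non-request edges. A node \emph{lies at} a port or colour if its edges contain that port or colour. For a loose arc $e$, let $\cN(e)$ consist of the bundles of its two ports and of its colour. For an arc $e$ in a star, let $\cN(e)$ consist of that star and the bundle of the port of $e$ which is not the centre. In both cases exactly one node of $\cN(e)$ lies at each port of $e$, and exactly one lies at its colour. For a node $a$ and an arc $e$, put
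\[u_a=\frac{|a|}D,\qquad \nu_a=\frac1{u_a}\sum_{e:\,a\in\cN(e)}x_e,\qquad y_e=\frac{x_e}{\prod_{b\in\cN(e)}u_b}.\]
Then $\nu_a\le1$ for all $a$, and $u_a\ge\theta$ if $a$ is a bundle. For distinct nodes $a,b$, let $y(a,b)$ be the sum of $y_e$ over the arcs with $a,b\in\cN(e)$. Two ports determine at most one arc, and the loose arcs with a given port and colour have weight less than $1/D$. Hence
\begin{equation}\label{eq:codeg}
y(a,b)\le\theta^{-3}/D\le n^{-0.87}\ \text{ for two bundles},\qquad y(a,b)\le\eta:=2n^{-0.08}\ \text{ in general}.
\end{equation}

\medskip\noindent\emph{The quantities to be preserved.}
Take a variable $\xi_a$ for each node $a$, and define
\[f_a(\xi)=\sum_{e:\,a\in\cN(e)}y_e\prod_{b\in\cN(e)\setminus\{a\}}\xi_b,\qquad\text{so that}\qquad f_a(u)=\nu_a.\]
For $\omega\in\Omega_1$, let $f_\omega(\xi)=\sum_\pi\omega(\pi)\sum_{a\text{ at }\pi}\nu_a\xi_a$. Then $f_\omega(u)=\sum_\pi\omega(\pi)x(\pi)$. For $\omega\in\Omega_2$, let $f_\omega(\xi)=\sum_c\omega(c)\xi_{a(c)}$, where $a(c)$ is the spare bundle of $c$. Then $f_\omega(u)\ge\eps\|\omega\|/4$.

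We \emph{track} the polynomials $f_\omega$ and, separately, the linear part and the quadratic part of each $f_a$. These $O(n^2)$ polynomials are multilinear, of degree at most two, and have non-negative coefficients. Their values at $u$ are at most $2$. By (\ref{eq:codeg}), their partial derivatives are at most $\eta$ when all variables lie in $[0,1]$.

\medskip\noindent\emph{The exchanges.}
The \emph{profile} of a family of $d$ disjoint matchings in $\Gamma$ is the vector $\xi$ for which $d\xi_a$ is the number of edges of $a$ in these matchings. The edges of a node share a vertex, so $\xi_a\le1$. Every edge contains a port or a colour, so $\|\xi\|\le5n$. Our $D$ matchings have profile $u$. We reduce them to one matching in $\log_2D$ rounds. In each round we pair up the current matchings and perform two operations.
\begin{enumerate}[(a)]
\item Delete each non-request edge independently with probability $\theta$.
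\item Merge each pair into one matching. To do this, in each component of the union of the pair keep the edges of just one of the two matchings, chosen by an independent fair coin.
\end{enumerate}
All matchings still cover all requests. Before (a), the union of a pair consists of paths and cycles. Put $L=\lceil\theta^{-1}\log^2n\rceil$. Any $L$ successive non-request edges of such a path or cycle all survive (a) with probability at most $e^{-\log^2n}$. So with high probability, every component in (b) has at most $L$ non-request edges. We always choose an outcome of (a) with this property.

Consider either operation, taking $d$ matchings with profile $\xi$ to matchings with profile $\xi'$. It makes an independent choice for each \emph{unit}, where a unit is a non-request edge in (a) and a component in (b). Let $d\,s_j(a)$ be the number of edges of the node $a$ in unit $j$. Then $\sum_js_j=\xi$ and $\|s_j\|\le L$. The contribution of unit $j$ to $\xi'$ lies between $0$ and $2s_j$, coordinatewise. In particular $\xi'\le2\xi$.

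Let $f$ be a tracked polynomial with $f(\xi)\le3$. Changing the choice at unit $j$ changes $f(\xi')$ by at most
\[c_j=\sum_a2s_j(a)\min\{\eta,\,2\partial_af(\xi)\}.\]
We have $c_j\le2L\eta$ and $\sum_jc_j\le4\sum_a\xi_a\partial_af(\xi)\le8f(\xi)$. So $\sum_jc_j^2\le48L\eta\le n^{-0.06}$. By McDiarmid's inequality, with high probability $|f(\xi')-\E f(\xi')|\le\theta$ for all such $f$ simultaneously. We choose an outcome with this property.

It remains to control the expectations. In (a) we have $(1-2\theta)f(\xi)\le\E f(\xi')\le f(\xi)$. In (b) we have $\E\xi'=\xi$ and $|\mathrm{Cov}(\xi'_a,\xi'_b)|\le\sum_js_j(a)s_j(b)$. A monomial $\xi_a\xi_b$ only occurs when $a$ and $b$ are bundles, and its coefficients in all tracked polynomials sum to at most $y(a,b)$. So in (b), summing over the tracked polynomials gives
\[\sum_f|\E f(\xi')-f(\xi)|\le n^{-0.87}\sum_j\|s_j\|^2\le n^{-0.87}\cdot5nL\le n^{0.15}.\]
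At most $n^{0.16}$ terms on the left exceed $\theta$. Each of them belongs to the quadratic part of some $f_a$. We stop tracking this quadratic part and call $a$ \emph{exceptional}. Every polynomial which is still tracked changes by at most $9\theta$ in the round. Since $9\theta\log_2D\le\zeta$, the assumption $f(\xi)\le3$ holds throughout.

We end with a single matching $M$, whose profile $\xi$ is a $0/1$ vector. There are at most $n^{0.17}$ exceptional nodes, and
\begin{equation}\label{eq:final}
f_\omega(\xi)=f_\omega(u)\pm\zeta\ \text{ for all }\omega,\qquad f_a(\xi)=\nu_a\pm2\zeta\ \text{ for non-exceptional }a.
\end{equation}

\medskip\noindent\emph{Choosing the arcs.}
Call a node $a$ \emph{chosen} if $\xi_a=1$. Let $c_i$ be the colour matched to $i$ in $M$, and let $R$ be the set of colours whose spare bundle is chosen. Then (iii) follows from (\ref{eq:final}).

Let $\mathcal H$ be the hypergraph whose edges are the sets $\cN(e)$ consisting only of chosen nodes. Give $\cN(e)$ weight $y_e$, so that the weight at a chosen node $a$ is $f_a(\xi)$. Since $M$ has at most one edge at each port and each colour, every matching of $\mathcal H$ gives a set $F$ of arcs satisfying (i). For $\omega\in\Omega_1$, let $g_\omega(e)$ be the $\omega$-weight of the two ports of $e$. By (\ref{eq:final}),
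\begin{equation}\label{eq:test}
\sum_{\cN(e)\in\mathcal H}y_eg_\omega(e)=\sum_\pi\omega(\pi)\sum_{a\text{ at }\pi}\xi_af_a(\xi)\ge f_\omega(\xi)-4\zeta-n^{0.17-0.25}\ge f_\omega(u)-6\zeta.
\end{equation}
The weight at an exceptional node $a$ is at most $2+\theta^{-3}$. Indeed, the linear part of $f_a$ was tracked to the end, and a loose arc has $y_e\le\theta^{-3}x_e$. So deleting the exceptional nodes removes total weight at most $2n^{0.2}$, and lowers the left side of (\ref{eq:test}) by at most $4n^{-0.05}$. After this deletion, apply Lemma~\ref{lem:nibble} with the weights $y/(1+2\zeta)$ and the functions $g_\omega$. The resulting set $F$ satisfies (ii).
\end{proof}

\section{Hamilton cycles in bounded colourings}
We now prove Theorem~\ref{thm:main}. We may assume that $\eps\le1/10$. Fix a $(1-\eps)n/2$-bounded colouring of $K_n$, with vertex set $V$. As long as two colours each have at most $(1-\eps)n/4$ edges, merge them. This creates no new rainbow subgraphs, so we may assume that there are at most $3n$ colours. We will often use that $\sum_vd_c(v)\le n$ for every colour $c$.

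\subsection*{Light edges and disjoint choices}
\begin{lemma}\label{lem:light}
If $t\ge n^{-0.1}$, then at most $3tn$ vertices have $\ell(v)<tn$.
\end{lemma}
\begin{proof}
For each colour $c$, fewer than $n^{0.3}$ vertices have $d_c(v)>n^{0.7}$. So at most $2n^{1.6}$ edges are light at neither end. If $U$ is the set of vertices with $\ell(v)<tn$, it follows that $\binom{|U|}2\le tn|U|+2n^{1.6}$. This fails when $|U|>3tn$.
\end{proof}

The next lemma is a standard random greedy argument. In its applications the resources will be vertices and colours.

\begin{lemma}\label{lem:select}
For all $C,\sigma>0$ there is $\rho_0>0$ such that the following holds. Let $S_1,\dots,S_m$, where $m\le n$, be random objects, each using at most $C$ elements of a set of resources. Suppose that every resource $r$ satisfies
\[\mathbb P(S_i\text{ uses }r)\le n^{-0.2}\ \text{ for all }i,\qquad\sum_i\mathbb P(S_i\text{ uses }r)\le\rho_0.\]
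Suppose that we are given at most $n^3$ \emph{tests}, where a test is a sequence $g=(g_1,\dots,g_m)$ of functions with values in some interval $[0,t_g]$. Then there are possible values $s_i$ of $S_i$, no two using a common resource, such that every test satisfies
\[\sum_ig_i(s_i)\le(1+\sigma)\sum_i\E g_i(S_i)+O(t_g\log n).\]
\end{lemma}
\begin{proof}
We may assume that $\sigma\le1$. Take $\tau\in(0,1)$ with $\frac{1+\tau}{1-\tau}\le1+\sigma$, and let $\rho_0=\tau/(4C)$. For each $j$ add one more test. In it, $g_i(s)$ is the probability that $S_j$ shares a resource with $s$ if $i<j$, and is $0$ otherwise. This test has $t_g=Cn^{-0.2}$ and $\sum_i\E g_i(S_i)\le C\rho_0$.

Choose $s_1,s_2,\dots$ in turn, sampling $s_j$ from $S_j$ conditioned on avoiding the resources already used. If this condition has probability less than $1-\tau$, stop, and count all remaining terms of all tests as $0$. Given the past, $g_j(s_j)$ has mean at most $m_j=\E g_j(S_j)/(1-\tau)$. By convexity, $\exp(\tau g_j(s_j)/t_g)$ has conditional mean at most $\exp(\tau(1+\tau)m_j/t_g)$. Markov's inequality now shows that
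\[\sum_jg_j(s_j)\le(1+\tau)\sum_jm_j+4\tau^{-1}t_g\log n\]
fails with probability at most $n^{-4}$. Take an outcome in which this holds for all tests. Then the added tests have value less than $\tau$, so the process did not stop.
\end{proof}

\subsection*{Step 1: Roots and an absorber}
Set
\[\mu=\eps/100,\qquad\lambda=\log^{-3}n,\qquad\rho=\log^{-4}n,\qquad\delta=\log^{-8}n,\qquad k=\lceil\log^3n\rceil.\]
The set $Z$ of \emph{roots} contains every vertex with $\ell(v)<\delta n$, and every other vertex independently with probability $\delta$. For $v\notin Z$, let $E_v$ be the set of edges from $v$ to $Z$ which are light at $v$. By Lemma~\ref{lem:light} and Chernoff's bound, we can fix $Z$ so that
\begin{equation}\label{eq:Z}
|Z|\le5\delta n,\qquad|E_v|\ge\delta^2n/2\ \text{ for all }v\notin Z.
\end{equation}

Let $H=Z\cup\{v:\ell(v)<\lambda n\}$, so that $|H|\le4\lambda n$. These are the vertices which cannot afford to lose a large star. A colour $c$ is \emph{banned} if $d_c(v)\ge n/\log^2n$ for some $v\in H$. There are at most $|H|\log^2n=o(n)$ banned colours. An edge is \emph{allowed} if it is disjoint from $Z$ and its colour is not banned. All but $o(n^2)$ edges are allowed.

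A vertex $v$ is \emph{good} if $\ell(v)\ge2\mu n$ and at most $\mu n$ edges at $v$ are not allowed. No root is good. By Lemma~\ref{lem:light}, all but at most $7\mu n$ vertices are good. A \emph{connector} from $u$ to $v$ is a rainbow path $uv_1\dots v_jv$ of allowed edges, with $j\ge2$, whose first edge is light at $u$ and whose last edge is light at $v$.

\begin{lemma}\label{lem:connect}
There are $j_0$ and $\kappa>0$, depending only on $\eps$, with the following property. For any distinct good vertices $u,v$, there is $j\le j_0$ such that at least $\kappa n^j$ connectors from $u$ to $v$ have $j$ internal vertices.
\end{lemma}
\begin{proof}
A \emph{$u$-walk} is a walk of allowed edges which starts at $u$ with an edge that is light at $u$, and in which consecutive edges have different colours. A $u$-walk with $i$ edges is given weight $n^{1-i}$. Put $\beta=\eps\mu/3$ and $\kappa_i=(\beta/2)^{i-1}$. Call a vertex $w$ \emph{$i$-free} if, for every colour $f$, the $u$-walks to $w$ with at most $i$ edges and last colour different from $f$ have total weight at least $\kappa_i$. An $i$-free vertex is also $(i+1)$-free. We first show that at least $\beta n/2$ vertices are $i_0$-free, where $i_0=\lceil2/\beta\rceil+1$.

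We grow sets $A_1\subseteq A_2\subseteq\cdots$. Each $a\in A_i$ has a colour $f(a)$, and the $u$-walks to $a$ with at most $i$ edges and last colour $f(a)$ have total weight at least $\kappa_i$. For $A_1$ take the ends of the $u$-walks with one edge, so that $|A_1|\ge\mu n$.

Given $A_i$, call a pair $(a,b)$ \emph{new} if $a\in A_i$, the edge $ab$ is allowed, $c(ab)\ne f(a)$, and either $b\notin A_i$ or $c(ab)\ne f(b)$. The number of new pairs is at least
\[|A_i|(n-1)-2|A_i|\cdot\frac{(1-\eps)n}2-o(n^2)\ge2\beta n^2.\]
So at least $\beta n$ vertices $b$ are in at least $\beta n$ new pairs $(a,b)$. Fix such a vertex $b$. Each new pair $(a,b)$ gives $u$-walks ending with $ab$ of total weight at least $\kappa_i/n$. There are three cases.
\begin{itemize}
\item If $b\in A_i$, then $b$ is reached with weight at least $\kappa_i$ in colour $f(b)$, and with weight at least $\beta\kappa_i$ in other colours. So $b$ is $(i+1)$-free.
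\item If $b\notin A_i$ and every colour occurs on fewer than $\beta n/2$ of these pairs, then again $b$ is $(i+1)$-free.
\item Otherwise, let $f(b)$ be a colour occurring on at least $\beta n/2$ of these pairs, and put $b$ in $A_{i+1}$.
\end{itemize}
Thus either $\beta n/2$ vertices are $(i+1)$-free, or $|A_{i+1}|\ge|A_i|+\beta n/2$. The latter cannot hold for all $i<i_0$, which proves our assertion. The same argument applies to $v$.

There are therefore $\Omega(n^2)$ allowed edges $ww'$ such that $w$ is $i_0$-free for $u$ and $w'$ is $i_0$-free for $v$. For each of them, join the $u$-walks to $w$ with the $v$-walks to $w'$, taking only walks with at most $i_0$ edges and last colour different from $c(ww')$. If the combined walk has $j$ internal vertices, then the product of the two weights is $n^{2-j}$. Each combined walk arises at most $2i_0$ times. So for some $j$ with $2\le j\le2i_0$, we get $\Omega(n^j)$ walks $uv_1\dots v_jv$ in which consecutive edges have different colours.

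Only $O(n^{j-1})$ of these repeat a vertex. Suppose that one of the others has two disjoint edges of the same colour. If one of the two edges avoids $u$ and $v$, then there are at most $n$ choices for its ordered pair of ends once the other vertices are fixed. Otherwise they are the first and last edges, and there are at most $n^{0.7}$ choices for $v_1$ once the other vertices are fixed. So all but $O(n^{j-0.3})$ of our walks are connectors.
\end{proof}

We also need Bene\v{s} networks (see \cite{Benes} and \cite[Section 3.2]{Leighton}). For every power of two $N\ge2$, there is a graph $B$ with $(2\log_2N+1)N$ vertices and maximum degree at most $4$, containing disjoint $N$-sets $W^+$ and $W^-$, with the following property. For every bijection $\psi:W^+\to W^-$, there are vertex-disjoint paths in $B$ joining each $w\in W^+$ to $\psi(w)$.

Let $e_c$ be the number of colour $c$ edges with exactly one end in $Z$.

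\begin{lemma}\label{lem:absorber}
There are a set $A\subseteq V\setminus Z$, a set $Q$ of colours, disjoint sets $W^-,W^+\subseteq A$, and pairwise disjoint $k$-sets $W^-(z)\subseteq W^-$ and $W^+(z)\subseteq W^+$ for $z\in Z$, with the following properties.
\begin{enumerate}[({A}1)]
\item Suppose that $P_1,\dots,P_t$ are vertex-disjoint paths from $\bigcup_zW^-(z)$ to $\bigcup_zW^+(z)$ whose interiors partition $V\setminus A$. If their union is rainbow and has no colour in $Q$, then $K_n$ has a rainbow Hamilton cycle.
\item $|A|,|Q|=O(\rho n)$, and $\sum_{c\in Q}\ell_c(v)=O(\rho n)$ for every vertex $v$.
\item $d_Q(v)=o(n)$ for every $v\in H$, and $\sum_v\ell_c(v)d_Q(v)=O(\rho n^2)$ for every colour $c$.
\item For every $v\notin Z$, only $o(|E_v|)$ edges of $E_v$ have a colour in $Q$.
\item Call the edges from $z$ to $W^-(z)\cup W^+(z)$ \emph{private}. At every root, only $o(k)$ private edges have a colour in $Q$. Every colour $c$ appears on at most $(1+\eps/10)2ke_c/n+o(k)$ private edges in total.
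\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The template.} Take a Bene\v{s} network $B$ with $k|Z|<N\le2k|Z|$. Choose the sets $W^\pm(z)$ inside $W^\pm$, and choose vertices $s^\pm\in W^\pm$ outside them. List $V(B)$ as $w_1,\dots,w_m$, with $w_1,w_m\notin\{s^-,s^+\}$. Form a graph $J$ from $B$ as follows. For each $i$ add two new vertices $w_i',w_i''$ and the triangle $w_i'w_iw_i''$. Then add the edges $w_i''w_{i+1}'$ for $i<m$, the edge $w_m''s^+$, and the edge $e^*=s^-w_1'$. The graph $J$ has maximum degree at most $7$, and it has $O(k|Z|\log n)=O(\rho n)$ vertices.

\medskip\noindent\emph{The construction.} We apply Lemma~\ref{lem:select} three times.

In the first round we identify the vertices of $J$ with distinct vertices of $K_n$. The object for each vertex of $J$ is a uniformly random good vertex.

In the second round we choose a \emph{gadget} for each edge $uv\ne e^*$ of $J$. A gadget is a connector $uv_1\dots v_jv$ together with two further good vertices $p,q$, such that
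\begin{itemize}
\item $pv_1\dots v_jq$ is a rainbow path of allowed edges, and
\item $pq$ is allowed, and its colour does not appear on the connector.
\end{itemize}
With $j$ as in Lemma~\ref{lem:connect}, there are $\Omega(n^{j+2})$ gadgets. Indeed, for all but $o(n^j)$ connectors, each of $v_1$ and $v_j$ is in at most $\mu n$ edges that are not allowed. Then there are at least $n/3$ good vertices $p$ such that $pv_1$ is allowed and $c(pv_1)\ne c(v_1v_2)$, and similarly for $q$. Only $o(n^{j+2})$ of the resulting tuples repeat a vertex, have $pq$ not allowed, or have one of $pv_1,v_jq,pq$ sharing its colour with an edge of the gadget disjoint from it. The other tuples are gadgets. The object for $uv$ is a uniformly random gadget with this value of $j$.

Let $(p_1,q_1),\dots,(p_r,q_r)$ be the pairs $(p,q)$ of the chosen gadgets. In the third round we choose connectors from $s^-$ to $p_1$, from $q_i$ to $p_{i+1}$ for each $i<r$, and from $q_r$ to $w_1'$. Each object is uniformly random among the connectors given by Lemma~\ref{lem:connect}.

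The resources used by an object are its vertices, other than the prescribed ends of a connector, and the colours of all its edges. Let $A$ and $Q$ be the sets of vertices and colours used in the three rounds.

\medskip\noindent\emph{The estimates.} Consider the following weight functions on the resources. Each is zero where not specified.
\begin{enumerate}[(a)]
\item $\omega=1/n$ on all resources.
\item For each colour $c$: $\omega(v)=\ell_c(v)/n$ on vertices $v$.
\item For each vertex $v$: $\omega(c)=\ell_c(v)/n$ on colours $c$.
\item For each colour $c$: $\omega(c')=n^{-2}\sum_v\ell_c(v)d_{c'}(v)$ on colours $c'$.
\item For each $v\notin Z$: $\omega(c)$ is the proportion of the edges of $E_v$ which have colour $c$.
\item For each $v\in H$: $\omega(c)=d_c(v)/n$ on colours $c$ which are not banned.
\end{enumerate}
All have $\|\omega\|\le4$. We have $\max\omega\le n^{-1/4}$ in (a)--(e), and $\max\omega\le\log^{-2}n$ in (f). We ensure that no resource is used twice, and that after each round the set $U$ of resources used so far satisfies
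\begin{equation}\label{eq:sparse}
\omega(U)=O(\rho+\max\omega\cdot\log n)\qquad\text{for each of these }\omega.
\end{equation}

In every round, an object uses a given vertex with probability $O(1/n)$. An object with prescribed ends $u,v$ uses a given colour $c$ with probability $O((1+\ell_c(u)+\ell_c(v))/n)$. Apply (\ref{eq:sparse}) to the earlier rounds. By (a) and (c), an object uses a resource from an earlier round with probability $O(\rho)$. We condition on this not happening, which increases probabilities by a factor of at most $1+o(1)$. There are $O(\rho n)$ objects, and each previously used vertex is a prescribed end of at most $7$ of them. So by (b), every resource is used by $O(\rho)$ objects in expectation. Thus Lemma~\ref{lem:select} applies. For each $\omega$ we take the test in which $g_i(s)$ is the $\omega$-weight of the resources used by $s$. This gives (\ref{eq:sparse}) for the current round. Properties (A2)--(A4) follow from (\ref{eq:sparse}), since $Q$ contains no banned colour.

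For (A5) we take $\sigma=\mu$ in the first round, and add tests which count private edges of a given colour. The total number of private edges of colour $c$ has expectation at most $2ke_c/((1-7\mu)n)$, which gives the second part of (A5). If $c$ is not banned, then the number of private edges of colour $c$ at a given root has expectation $O(k/\log^2n)$, because $Z\subseteq H$. So we can ensure that this number is $O(\log n)$. In the last two rounds we then include one more weight function for each root $z$. It gives each colour which is not banned its proportion among the private edges at $z$. Its maximum is $O(\log^{-2}n)$, so (\ref{eq:sparse}) gives the first part of (A5).

\medskip\noindent\emph{The absorbing property.} Let $P_i$ run from $a_i\in W^-$ to $b_i\in W^+$. Put $b_0=s^+$ and $a_{t+1}=s^-$. Take vertex-disjoint paths in $B$ from $b_i$ to $a_{i+1}$ for $0\le i\le t$. Let $P_0$ be the path $s^-w_1'w_1''\dots w_m'w_m''s^+$, with $w_i$ inserted between $w_i'$ and $w_i''$ whenever $w_i$ is on none of these paths in $B$. Together with $P_1,\dots,P_t$, all these paths form one cycle. It passes through $V(J)\cup(V\setminus A)$ and contains $e^*$.

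Now replace each edge of $J$ on this cycle, other than $e^*$, by the connector of its gadget. Replace $e^*$ by the connectors from the third round, joining $p_i$ to $q_i$ as follows. If the connector of the $i$th gadget has been used, take the edge $p_iq_i$. If not, take the path $p_iv_1\dots v_jq_i$. The result is a Hamilton cycle of $K_n$. Each object contributes a rainbow set of edges, and different objects use disjoint subsets of $Q$. So the cycle is rainbow, proving (A1).
\end{proof}

\subsection*{Step 2: A fractional path cover}
Fix the sets given by Lemma~\ref{lem:absorber}. Let $V'=V\setminus(A\cup Z)$ and $n'=|V'|=n-O(\rho n)$. Let $e_c'$ be the number of colour $c$ edges inside $V'$. Let $\Omega_1$ consist of the following weight functions on the ports of $V'$: the constant function $1/n$ and, for each colour $c$, the function giving weight $\ell_c(v)/n$ to both ports of each vertex $v$. These have $\|\omega\|\le2$ and $\max\omega\le n^{-0.3}$.

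\begin{lemma}\label{lem:frac}
There is a weight function $x$ on the arcs inside $V'$ such that the following hold.
\begin{enumerate}[(i)]
\item $\max x\le n^{-0.99}$. The arcs of positive weight have no colour in $Q$ and contain no directed cycle.
\item $x(\pi)\le1$ for every port $\pi$, and $x(c)\le(1+\eps/4)2e_c'/n+o(1)$ for every colour $c$.
\item $\sum_\pi\omega(\pi)(1-x(\pi))=O(n^{-0.001})$ for every $\omega\in\Omega_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first give each arc $uv$ inside $V'$ a capacity. If $c(uv)\in Q$, the capacity is $0$. Otherwise it is $(1+\eps/4)/n$, plus a bonus of $4d_Q(w)/(\lambda n^2)$ for each $w\in\{u,v\}$ at which the edge $uv$ is light. The arcs $uv$ and $vu$ have the same capacity, and it is at most $10/(\lambda n)$. By (A3), the arcs of colour $c$ have total capacity at most
\begin{equation}\label{eq:cap}
(1+\eps/4)\frac{2e_c'}n+\frac8{\lambda n^2}\sum_v\ell_c(v)d_Q(v)=(1+\eps/4)\frac{2e_c'}n+o(1).
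\end{equation}

The arcs leaving any $v\in V'$ have total capacity at least $1$. Indeed, without bonuses they have capacity at least $(1+\eps/4)(n'-1-d_Q(v))/n$. For $v\in H$ this is enough by (A3). If $v\notin H$, then by (A2) at least $\lambda n/2$ edges inside $V'$ are light at $v$ and have colours outside $Q$. Their bonuses add at least $2d_Q(v)/n$, which is again enough.

We want a weight function $\bar x$, bounded by the capacities, with $\bar x(\pi)=1$ for every port. By the max-flow min-cut theorem, it exists if for all $X,Y\subseteq V'$ the total capacity $\mathrm{cap}(X,Y)$ of the arcs from $X$ to $Y$ is at least $|X|+|Y|-n'$. We may assume that $|X|\le|Y|$ and $|Y|\ge n'/2$. If $|X|\le\lambda n/10$, then
\[\mathrm{cap}(X,Y)\ge|X|-|X|(n'-|Y|)\frac{10}{\lambda n}\ge|X|+|Y|-n'.\]
Otherwise, the number of arcs from $X$ to $Y$ with colours outside $Q$ is at least $|X||Y|-n-|Q|n=(1-o(1))|X||Y|$, because $\rho=o(\lambda)$. Hence $\mathrm{cap}(X,Y)\ge|X||Y|/n'\ge|X|+|Y|-n'$. So $\bar x$ exists.

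To remove the directed cycles, let $h=\lceil n^{0.001}\rceil$ and give each vertex of $V'$ an independent uniformly random level in $\{1,\dots,h\}$. Put $x_{uv}=(h-1)\bar x_{uv}$ if $v$ is exactly one level above $u$, and $x_{uv}=0$ otherwise. Then (i) holds.

Fix a vertex $v$ and condition on its level. The $x$-weight of any fixed set of arcs containing $v$ is then a sum of at most $n$ independent terms in $[0,n^{-0.99}]$. It is therefore within $n^{-0.4}$ of its conditional mean with probability at least $1-2e^{-n^{0.18}}$. So with high probability all ports have weight at most $1$, and all ports outside levels $1$ and $h$ have weight at least $1-2/h$. By McDiarmid's inequality, with high probability the ports on levels $1$ and $h$ have $\omega$-weight at most $5/h$ for every $\omega\in\Omega_1$. This gives (iii).

Finally, fix a colour $c$. Assign each colour $c$ arc which is not light at both ends to an end at which it is not light. This gives fewer than $n^{0.3}$ sets of arcs. By the previous paragraph, with high probability the $x$-weight of each set exceeds its $\bar x$-weight by at most $n^{-0.4}$. Changing the level of a vertex $v$ changes the $x$-weight of the other colour $c$ arcs by at most $\ell_c(v)n^{-0.99}$, and the squares of these numbers sum to at most $n^{-0.28}$. By McDiarmid's inequality, with high probability $x(c)\le\bar x(c)+2n^{-0.1}$ for all $c$. Together with (\ref{eq:cap}), this gives (ii).
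\end{proof}

\subsection*{Step 3: Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $x$ from Lemma~\ref{lem:frac}. For each root $z$ introduce two requests, $(z,-)$ and $(z,+)$. Let $\phi_{(z,\pm)}$ be the distribution of the colour of a uniformly random edge from $z$ to $W^\pm(z)$ whose colour is not in $Q$. By (A5) and Lemma~\ref{lem:frac}(ii), every colour $c$ satisfies
\[x(c)+\sum_i\phi_i(c)\le(1+\eps/4)\frac{2(e_c+e_c')}n+o(1)\le(1+\eps/4)(1-\eps)+o(1)\le1-\eps/3.\]
For $v\in V'$, let $\omega_v(c)$ be the proportion of the edges of $E_v$ with colour $c$ if $c\notin Q$, and $0$ otherwise. By (A4) and (\ref{eq:Z}), we have $\|\omega_v\|=1-o(1)$ and $\max\omega_v\le n^{-1/4}$. Apply Lemma~\ref{lem:round} with $\Omega_1$ as above and $\Omega_2=\{\omega_v:v\in V'\}$. We obtain a set $F$ of arcs, a colour for each request, and a set $R$ of spare colours. Only arcs of positive weight are used in the proof of that lemma, so $F$ consists of such arcs.

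The colours of the requests give every root $z$ a \emph{minus edge} to $W^-(z)$ and a \emph{plus edge} to $W^+(z)$. The set $F$ uses no port twice and has no directed cycle. So it partitions $V'$ into directed paths, some of which may be single vertices. Each path has two unused ports, one at its first vertex and one at its last vertex. All the edges chosen so far have distinct colours outside $Q\cup R$. By Lemma~\ref{lem:round}(ii) and Lemma~\ref{lem:frac}(iii),
\begin{equation}\label{eq:left}
\text{the unused ports have $\omega$-weight $O(n^{-\alpha})$ for every }\omega\in\Omega_1.
\end{equation}

By Lemma~\ref{lem:round}(iii) and (\ref{eq:Z}), for every $v\in V'$ at least $\eps\delta^2n/10$ edges of $E_v$ have a colour in $R\setminus Q$. For each unused port, at a vertex $v$ say, consider a uniformly random such edge $vz$. Regard it as an object using the resources $z$ and $c(vz)$. It uses a given root with probability $O(\delta^{-2}/n)$, and a given colour $c$ with probability $O(\delta^{-2}\ell_c(v)/n)$. By (\ref{eq:left}), every resource is used by $O(\delta^{-2}n^{-\alpha})=o(1)$ objects in expectation. So Lemma~\ref{lem:select} gives an edge for each unused port, such that these edges go to distinct roots and have distinct colours in $R\setminus Q$.

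We now perform the switches. Let $P$ be a path of $F$, and suppose that its first vertex has been joined to the root $z$ and its last vertex to the root $z'$. Delete the plus edge of $z$ and the minus edge of $z'$. This leaves a path $w^-zPz'w^+$ with $w^-\in W^-(z)$ and $w^+\in W^+(z')$. A root $z$ which is not joined to any path keeps both its edges, and these form a path from $W^-(z)$ to $W^+(z)$.

The resulting paths are vertex-disjoint, and their interiors partition $V'\cup Z=V\setminus A$. Their union is rainbow and has no colour in $Q$. By (A1), there is a rainbow Hamilton cycle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix $\eps\le1/10$ and let $b=\lfloor(1-\eps)n/2\rfloor$. From every colour class with more than $b$ edges, remove all but $b$ of them. At most $0.6\eps n^2$ edges are removed, so we can recolour them with at most $2\eps n$ new colours, each used at most $b$ times. By Theorem~\ref{thm:main}, the new colouring has a rainbow Hamilton cycle. At least $(1-2\eps)n$ of its edges still have their original colours.
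\end{proof}

\section{Concluding remarks}
We finish with three questions which our proof does not answer.

\subsubsection*{The second order term}
Let $b(n)$ be the largest $b$ such that every $b$-bounded colouring of $K_n$ has a rainbow Hamilton cycle. Theorem~\ref{thm:main} shows that $n/2-b(n)=o(n)$. What is the true order of this difference? In the related setting of equi-$n$-squares, every transversal may have to miss $\Omega(\sqrt n)$ rows~\cite{CCHMP}, so the answer may be a power of $n$.

\subsubsection*{Latin transversals}
Erd\H{o}s and Spencer~\cite{ES} proved that an $n\times n$ array has a transversal with distinct symbols if no symbol appears more than $(n-1)/16$ times. The analogue of Theorem~\ref{thm:main} would allow $(1-o(1))n$ appearances. Our argument does not prove this, because Lemma~\ref{lem:light} has no bipartite counterpart: every row of an array may contain only a few different symbols.

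\subsubsection*{Many cycles}
Under local assumptions, the papers~\cite{KKKO,MPS} find $(1-o(1))n/2$ edge-disjoint rainbow Hamilton cycles. It would be interesting to know whether the local assumptions can be removed from these results too.

\end{document}
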